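\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\angles}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Energy-critical NLS on domains and surfaces]{Well-posedness for the energy-critical Schr\"odinger equation on arbitrary planar domains and closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Schr\"odinger equation with nonlinearity $u(e^{4\pi|u|^2}-1)$ on an arbitrary open subset of the plane and on an arbitrary closed surface. Using dispersive estimates for dyadic blocks, we show that the supremum of a linear wave satisfies a Moser--Trudinger inequality in time, with the sharp threshold $4\pi$. This gives global well-posedness whenever the Hamiltonian is at most one. At every higher level the flow fails to be uniformly continuous.
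\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u-Vu=f(u),\qquad f(u)=u\bigl(e^{4\pi|u|^2}-1\bigr),
\end{equation}
posed on $\R\times\Omega$ in either of two settings.
\begin{itemize}
\item[(a)] $\Omega$ is any nonempty open subset of $\R^2$, the Dirichlet condition is imposed, and $0\le V\in L^1_{\rm loc}(\Omega)$. We put $X=\{u\in H^1_0(\Omega):V|u|^2\in L^1\}$.
\item[(b)] $\Omega$ is a smooth closed Riemannian surface and $V=0$. We put $X=H^1(\Omega)$.
\end{itemize}
The initial value $u(0)=u_0$ is taken in the energy space $X$, normed by
\[
\norm{u}_X^2=\norm{u}_2^2+Q(u),\qquad Q(u)=\int_\Omega\bigl(|\nabla u|^2+V|u|^2\bigr).
\]
Let $A$ be the self-adjoint operator of the form $Q$, and let $S(t)=e^{-itA}$. A solution on an interval $I\ni0$ is a function $u\in C(I;X)$ such that
\[
u(t)=S(t)u_0-i\int_0^tS(t-s)f(u(s))\,ds .
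\]
The integral makes sense in $L^2$ by Lemma \ref{static} below.

Formally, the flow conserves $\norm{u}_2$ and the Hamiltonian
\[
\HH(u)=Q(u)+\int_\Omega W(u),\qquad
W(u)=\frac{e^{4\pi|u|^2}-1-4\pi|u|^2}{4\pi}.
\]
Gaussian growth is the fastest for which $\HH$ is finite on $X$, and Moser's inequality \cite{Mo} singles out the level $\HH=1$. For this reason \eqref{nls} is called the energy-critical Schr\"odinger equation in two dimensions.

On the whole plane with $V=0$, small solutions were constructed by Nakamura and Ozawa \cite{NO}. Colliander, Ibrahim, Majdoub and Masmoudi \cite{CIMM} proved global well-posedness for $\HH(u_0)\le1$. They also found unstable sequences of data, but these have unbounded Hamiltonian, and they remark that they could not treat slightly supercritical data. Their local theory combines a sharp logarithmic inequality with the lossless Strichartz estimate in $L^4_tC^{1/2}_x$.

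In other geometries the Strichartz estimates generally lose derivatives. The $L^q_t$ estimate loses $\gamma/q$ of them, with $\gamma=1$ on closed surfaces (Burq, G\'erard and Tzvetkov \cite{BGT}) and $\gamma=4/3$ on smooth bounded domains (Blair, Smith and Sogge \cite{BSS}, improving on Anton \cite{An}). Such a loss is harmless for power nonlinearities, but for \eqref{nls} it lowers the threshold. Indeed, one then controls $L^q_tC_x^{(2-\gamma)/q}$, and the logarithmic inequality gives integrability in time of $\exp(4\pi\norm{u}_\infty^2)$ only for $Q(u_0)<1-\gamma/2$. The threshold $1$ has been reached for the wave equation on smooth bounded domains by Ibrahim and Jrad \cite{IJ}. For the Schr\"odinger equation on compact surfaces, Longmou-Moffo and Sy \cite{LS} recently took a probabilistic approach based on invariant measures.

On a general open set no Strichartz estimate can improve on Sobolev embedding by a power of the frequency. The ground states of a disjoint union of shrinking discs show this. The method of Brezis and Gallouet \cite{BG} handles the cubic equation, and so do the energy-space arguments of Vladimirov \cite{Vl} and Ogawa \cite{Og}; see also \cite{Ha}. Ozawa and Visciglia \cite{OV} reached the quartic equation on extension domains. Exponential growth is beyond these methods.

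We show that the threshold does not depend on the geometry. The first result concerns the linear flow.

\begin{theorem}[Moser--Trudinger inequality in time]\label{linthm}
For every $\beta<4\pi$ there is a constant $C_\beta$ such that
\begin{equation}\label{MT}
\int_0^1\exp\bigl(\beta\norm{S(t)\phi}_\infty^2\bigr)\,dt\le C_\beta
\qquad\text{whenever }\norm{\phi}_X\le1 .
\end{equation}
In setting {\rm(a)} the constant is independent of $\Omega$ and $V$. If $\beta>4\pi$, the estimate fails for every $\Omega$ and $V$.
\end{theorem}

\begin{theorem}[Local existence]\label{locthm}
For every $u_0\in X$, equation \eqref{nls} has a unique maximal solution. It conserves $\norm{u}_2$ and $\HH(u)$. On each compact subinterval $I$ of its lifespan, the solution map is defined and Lipschitz from a neighbourhood of $u_0$ in $X$ to $C(I;X)$. If $u_0\in D(A)$, then $u\in L^\infty(I;D(A))$.
\end{theorem}

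\begin{theorem}[Global existence]\label{globthm}
The solution is global if $\HH(u_0)\le1$. More generally, it is global if
\begin{equation}\label{thr}
\HH(u_0)<1+\HH(v)\qquad\text{for all $v\in X$ with }\norm{v}_2=\norm{u_0}_2 .
\end{equation}
Two solutions with Hamiltonian at most $1-\varepsilon$ and $L^2$ norm at most $R$ satisfy
\[
\norm{u(t)-v(t)}_X\le Ce^{C|t|}\norm{u_0-v_0}_X,\qquad C=C(\varepsilon,R).
\]
\end{theorem}

\begin{theorem}[Instability above the threshold]\label{instthm}
For every $\varepsilon>0$ there are solutions $u_n,v_n$, defined on intervals $[0,t_n]$ with $t_n\to0$, such that $\HH(u_n)=1+\varepsilon$, $\HH(v_n)<1$, and
\[
\norm{u_n(0)}_2+\norm{u_n(0)-v_n(0)}_X\to0,\qquad
\inf_n\norm{u_n(t_n)-v_n(t_n)}_X>0 .
\]
\end{theorem}

\begin{remark}
To our knowledge, Theorems \ref{linthm} and \ref{globthm} are new already for the disc and the round sphere. For $\Omega=\R^2$ and $V=0$, Theorem \ref{instthm} settles the case left open in \cite{CIMM}. On bounded domains and closed surfaces, \eqref{thr} admits data of arbitrarily large energy. We do not decide the endpoint $\beta=4\pi$ in \eqref{MT}, nor global existence when \eqref{thr} fails.
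\end{remark}

In Section 2 we replace the boundary by a bounded potential. Section 3 collects the estimates that use no dispersion. The dispersive estimate for one dyadic block is proved in Section 4, and the blocks are summed in Section 5. The theorems are proved in Section 6.

We end with some comments on the method. The overall plan comes from the work of Dinvay, Selberg and Tesfahun \cite{DST} on a Whitham--Boussinesq system, whose energy space also misses $L^\infty$ by a logarithm. Having no global decay estimate, they prove one for each dyadic block, use it to bring the local theory down to the energy level, and conclude by Hamiltonian conservation. Two further arguments are needed here.

The first deals with the boundary, near which a block need not disperse. We measure the influence of the boundary by $h_\lambda=\lambda^2(\lambda^2+A)^{-1}1$, a version of the landscape function of \cite{FM}. A block of frequency $\lambda$ disperses like a free wave up to an error $h_\lambda-h_\mu$, where $\mu\ll\lambda$. These errors telescope. Their sum plays the role of the series in Wiener's criterion; compare \cite{DM}.

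The second produces the constant $4\pi$. A block of frequency $2^k$ can be large during a time interval of length $4^{-k}$, but only during a few such intervals in a window of length $4^{m-k}$. As in \cite{BGT}, the windows are too short to give a lossless Strichartz estimate. However, the windows of scales at least $m$ apart are nested, so the gains multiply. Roughly, $n$ blocks can be large together only on a set of times of measure $4^{-n}$, and they produce an amplitude of at most $(n\log4/4\pi)^{1/2}$.

\section{Approximation of $A$ and a reformulation of the linear theorem}

Unless a dependence is indicated, constants are absolute in setting (a) and depend on the surface in setting (b). We say that $\psi$ has spectrum in $I$ if $\psi=\one_I(A)\psi$.

In this section we work in setting (a) and extend all functions by zero. Let $d(x)$ be the distance from $x$ to $\R^2\setminus\Omega$, with $d=\infty$ if $\Omega=\R^2$. Define
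\[
V_n=\min(V,n)+n^2\one_{\{d<1/n\}},\qquad A_n=-\Delta+V_n\quad\text{on }L^2(\R^2).
\]
The next lemma is a standard instance of convergence of forms; see \cite{DM}.

\begin{lemma}\label{approx}
Let $\lambda>0$ and $\psi\in L^2(\R^2)$. Then $z_n=(\lambda^2+A_n)^{-1}\psi$ converges in $L^2$ to $(\lambda^2+A)^{-1}(\psi|_\Omega)$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{zn}
\lambda^2\norm{z_n}_2^2+\norm{\nabla z_n}_2^2+\int V_n|z_n|^2=\angles{\psi,z_n}\le\lambda^{-2}\norm{\psi}_2^2 .
\end{equation}
It suffices to treat a subsequence along which $z_n\to z$ weakly in $H^1(\R^2)$ and almost everywhere. Put $\chi_n=\min(1,(2nd-1)_+)$. By \eqref{zn}, $\chi_nz_n$ is bounded in $H^1_0(\Omega)$ and $\norm{(1-\chi_n)z_n}_2=O(1/n)$. Hence $z\in H^1_0(\Omega)$. Also $\min(V,n)^{1/2}z_n\to V^{1/2}z$ weakly in $L^2$, so $z\in X$.

We may therefore pass to the limit in the equation for $z_n$, tested against any $\varphi\in X$ with compact support in $\Omega$. Such functions are dense in $X$: if $\varphi\ge0$ and real $\varphi_l\in C_c^\infty(\Omega)$ tend to $\varphi$ in $H^1$, then $\min(\varphi,\varphi_l^+)\to\varphi$ in $X$. Thus $z=(\lambda^2+A)^{-1}(\psi|_\Omega)$. Finally, \eqref{zn} and lower semicontinuity give
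\[
\limsup\lambda^2\norm{z_n}_2^2\le\angles{\psi,z}-Q(z)=\lambda^2\norm{z}_2^2,
\]
so the convergence in $L^2$ is strong.
\end{proof}

By the Stone--Weierstrass theorem, $g(A_n)\psi\to g(A)\psi$ for all $g\in C_0([0,\infty))$ and $\psi\in L^2(\Omega)$. Suppose that $\norm{\phi}_X<1$ and that $\phi$ has bounded spectrum. Choose $g\in C_c([0,\infty))$ equal to $1$ on that spectrum, and put $\phi^n=g(A_n)\phi$. Then
\[
\norm{(1+A_n)^{1/2}\phi^n}_2\to\norm{\phi}_X,\qquad e^{-itA_n}\phi^n\to S(t)\phi\quad\text{in }L^2 .
\]
The $L^\infty$ norm is lower semicontinuous on $L^2$. So Fatou's lemma transfers \eqref{MT} from $A_n$ to $A$, first for such $\phi$ and then by density for all $\norm{\phi}_X\le1$. Consequently, for the proof of \eqref{MT}, setting (a) may be replaced by the following one, provided that no constant depends on $V$.
\begin{itemize}
\item[(a$'$)] $\Omega=\R^2$ and $0\le V\in L^\infty(\R^2)$.
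\end{itemize}

\section{Non-dispersive estimates}

\subsection{Resolvent bounds}
Denote the kernels of $e^{z\Delta}$ and $(\lambda^2-\Delta)^{-1}$ on $\R^2$ by
\[
\Gamma_z(x)=\frac{e^{-|x|^2/4z}}{4\pi z},\qquad K_\lambda=\int_0^\infty e^{-\lambda^2s}\Gamma_s\,ds .
\]
In setting (a$'$), with $M=\norm{V}_\infty$, the equation $(\lambda^2+A)U=\psi$ reads
\[
U=K_{\sqrt{\lambda^2+M}}*\bigl(\psi+(M-V)U\bigr).
\]
Its Neumann series converges in $L^2$ and in $L^\infty$. Hence $(\lambda^2+A)^{-1}$ is well defined and preserves positivity on both spaces. For $\psi\ge0$ we have $U=K_\lambda*(\psi-VU)\le K_\lambda*\psi$. Since $\norm{K_\lambda}_2^2=1/(4\pi\lambda^2)$, we get
\begin{equation}\label{dom}
|(\lambda^2+A)^{-1}\psi|\le K_\lambda*|\psi|,\qquad
\norm{(\lambda^2+A)^{-1}\psi}_\infty\le\frac{\norm{\psi}_2}{\sqrt{4\pi}\,\lambda}.
\end{equation}
By Lemma \ref{approx}, these bounds remain true for $\psi\in L^2$ in setting (a). In particular,
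\begin{equation}\label{markov}
\norm{\psi}_\infty\le C\norm{\psi}_{D(A)},\qquad
\norm{(1+\epsilon A)^{-1}\psi}_\infty\le\norm{\psi}_\infty .
\end{equation}
In setting (b), \eqref{markov} is classical. There we also use the local Weyl law \cite{Ho}: if $e_i$ is an orthonormal basis of eigenfunctions with eigenvalues $\mu_i$, then uniformly in $x$
\begin{equation}\label{weyl}
\sum_{\mu_i\le s}|e_i(x)|^2=\frac{s}{4\pi}+O(s^{1/2}),\qquad s\ge1 .
\end{equation}

\begin{lemma}[Bernstein inequality with sharp constant]\label{bern}
If $v$ has spectrum in $[a,b]$, where $1\le a<b$, then
\[
\norm{v}_\infty\le\Bigl(\Bigl(\frac{1}{4\pi}\log\frac ba\Bigr)^{1/2}+C\Bigr)Q(v)^{1/2}.
\]
\end{lemma}

\begin{proof}
In setting (b), partial summation in \eqref{weyl} gives
$\sum_{a\le\mu_i\le b}\mu_i^{-1}|e_i(x)|^2\le\frac1{4\pi}\log(b/a)+C$,
and we apply the Cauchy--Schwarz inequality. In setting (a), write
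\[
v=a(a+A)^{-1}v+(b+A)^{-1}Av+\int_a^b(s+A)^{-2}Av\,ds .
\]
By \eqref{dom}, the first two terms are bounded by $CQ(v)^{1/2}$. The third is bounded by
\[
\int_a^b\frac{\norm{(s+A)^{-1}Av}_2}{\sqrt{4\pi s}}\,ds
\le\Bigl(\frac{1}{4\pi}\log\frac ba\Bigr)^{1/2}\Bigl(\int_0^\infty\norm{(s+A)^{-1}Av}_2^2\,ds\Bigr)^{1/2}.
\]
The last integral equals $Q(v)$ by the spectral theorem.
\end{proof}

\subsection{The function $h_\lambda$}
Here we are in setting (a$'$). Let $h_\lambda=\lambda^2(\lambda^2+A)^{-1}1$, so that $0\le h_\lambda\le1$. Direct computation gives, for $\mu<\lambda$,
\begin{gather}
1-h_\lambda=(\lambda^2+A)^{-1}V=K_\lambda*(Vh_\lambda),\label{h1}\\
h_\lambda-h_\mu=(\lambda^2-\mu^2)(\lambda^2+A)^{-1}(1-h_\mu)\ge0 .\label{h2}
\end{gather}
If $\psi$ has spectrum in $[0,\lambda^2]$, then $\psi'=(1+\lambda^{-2}A)\psi$ satisfies $\norm{\psi'}_\infty\le C\lambda\norm{\psi}_2$ by \eqref{dom}. Since $\psi=\lambda^2(\lambda^2+A)^{-1}\psi'$, it follows that
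\begin{equation}\label{h3}
|\psi(x)|\le C\lambda\norm{\psi}_2\,h_\lambda(x).
\end{equation}

\begin{lemma}[Capacity estimate]\label{cap}
Let $\rho\ge2$, $\mu=\rho^{-3}$ and $x\in\R^2$. Let $B$ be the disc of radius $\rho^2$ centred at $x$, and put $\omega=\int_BVh_1$. Then
\[
\min(1,\omega\log\rho)\le C\bigl(1-h_\mu(x)\bigr).
\]
\end{lemma}

\begin{proof}
Put $U=K_\mu*(\one_BVh_1)$. We have
\[
K_\mu-K_1\le\int_0^\infty\frac{e^{-\mu^2s}-e^{-s}}{4\pi s}\,ds=\frac{3}{2\pi}\log\rho .
\]
With \eqref{h1}, this gives $U\le1-h_1+\omega\log\rho$ everywhere. Therefore
\[
(\mu^2+A)U=\one_BVh_1+VU\le(1+\omega\log\rho)V,
\]
and so $U\le(1+\omega\log\rho)(1-h_\mu)$ by positivity and \eqref{h1}. On the other hand, for $|y|\le\rho^2$,
\[
K_\mu(y)\ge\int_{\rho^4}^{\rho^6}\frac{e^{-5/4}}{4\pi s}\,ds=c\log\rho .
\]
Hence $U(x)\ge c\,\omega\log\rho$. Comparing the two bounds proves the lemma.
\end{proof}

\subsection{Bounds on the nonlinearity at a fixed time}
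We return to settings (a) and (b). Ogawa's inequality \cite{Og} gives
\[
\norm{w}_q\le C\sqrt q\,\norm{w}_2^{2/q}\norm{w}_X^{1-2/q},\qquad 2\le q<\infty .
\]
On a surface this follows from the planar case by a partition of unity. Expanding the exponential, we find $\beta_0>0$ such that
\begin{equation}\label{trud}
\int|w|^2e^{\beta|w|^2}\le C\norm{w}_2^2\qquad\text{if }\beta\norm{w}_X^2\le\beta_0 .
\end{equation}

\begin{lemma}\label{static}
There is $\delta_0\in(0,1/4]$ such that, if $p\in X$, $\norm{p}_\infty\le M$ and $\norm{w}_X\le\delta_0$, then
\[
\norm{f(p+w)}_2^2+\int W(p+w)\le C(M)\bigl(\norm{p}_2^2+\norm{w}_2^2\bigr).
\]
Consequently $f:X\to L^2$ is locally bounded, and $\HH$ is continuous on $X$.
\end{lemma}

\begin{proof}
Using $e^s\le1+se^s$, we have
\begin{align*}
|f(p+w)|^2+W(p+w)&\le C(M)\bigl(|p|^2+|w|^2\bigr)e^{16\pi|w|^2}\\
&\le C'(M)\bigl(|p|^2+|w|^2e^{16\pi|w|^2}\bigr).
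\end{align*}
Now apply \eqref{trud}. The last assertions follow because $D(A)\subset L^\infty$ is dense in $X$ and $|W'|\le2|f|$.
\end{proof}

\section{Dispersive estimate for $S(t)\phi_k$}

In this section we work in setting (a$'$) or (b). Decompose $\phi=\sum_{k\ge0}\phi_k$, where $\phi_0=\one_{[0,1]}(A)\phi$ and $\phi_k=\one_{(4^{k-1},4^k]}(A)\phi$ for $k\ge1$. Write
\[
u_k(t)=S(t)\phi_k,\qquad a_k=2^k\norm{\phi_k}_2 .
\]
For $k\ge0$, let $\theta_k=h_{2^k}$ in setting (a$'$) and $\theta_k=1$ in setting (b). Let $\theta_k=0$ for $k<0$, and put $d_{k,j}=\theta_k-\theta_{k-3j}$. Since $\theta_k$ is nondecreasing in $k$ and at most $1$, we have at each point
\begin{equation}\label{tele}
0\le d_{k,j}\le1,\qquad\sum_{k\ge0}d_{k,j}\le3j .
\end{equation}

\begin{lemma}[Localized dispersive estimate]\label{block}
For all $k\ge0$, $j\ge1$ and $\eta>0$ there is a set $E(k,j,\eta)\subset[0,1)$ with the following properties.
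\begin{itemize}
\item[(i)] It is a union of dyadic intervals of length $4^{-k}$, and it is empty if $3j>k$.
\item[(ii)] Each dyadic interval of length $2^j4^{-k}$ contains at most $C(a_k/\eta)^4$ of these intervals.
\item[(iii)] For $t\in[0,1)\setminus E(k,j,\eta)$ and all $x$,
\[
|u_k(t,x)|\le(\eta+C2^{-j}a_k)\,\theta_k(x)+Ca_k\,d_{k,j}(x).
\]
\end{itemize}
\end{lemma}

If $3j>k$, then $d_{k,j}=\theta_k$, and (iii) follows from \eqref{h3} or \eqref{weyl}. So we assume $3j\le k$, and we normalize $a_k=1$.

In both settings we count intervals by the large values argument of Hal\'asz and Montgomery \cite{Mont}. Let $\psi_n\in L^2$ be indexed by $L$ distinct integers, and suppose that
\begin{equation}\label{gram}
|\angles{\psi_n,\psi_{n'}}|\le\frac{C}{1+|n-n'|},\qquad
|\angles{g,\psi_n}|>\eta,\qquad\norm{g}_2\le C .
\end{equation}
For suitable unimodular $c_n$ we then have
\[
L^2\eta^2\le C\Bigl\Vert\sum c_n\psi_n\Bigr\Vert_2^2\le CL\log(1+L)\le CL^{3/2}.
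\]
Thus \eqref{gram} implies $L\le C\eta^{-4}$.

\subsection{Proof of Lemma \ref{block} in the plane}
Rescale space by $2^k$ and time by $4^k$. This replaces $V$ by another bounded nonnegative potential, and $\phi_k$ by a function of $L^2$ norm $1$ with spectrum in $[0,1]$. With $\rho=2^j$ and $\mu=\rho^{-3}$, the functions $\theta_k$ and $\theta_{k-3j}$ become $h_1$ and $h_\mu$. The dyadic intervals in (i) and (ii) now have lengths $1$ and $\rho$.

Fix a dyadic window $[t_0,t_0+\rho)$, and let $t=t_0+\tau$ lie in it. Put
\[
w(t)=(1+A)u_k(t),\qquad g=e^Aw(t_0),\qquad\nu=Vh_1 .
\]
Then $\norm{g}_2\le2e$. By \eqref{h3}, $|e^{zA}w(t)|\le Ch_1$ for $0\le\operatorname{Re}z\le1$. We integrate the identity
\[
\frac{d}{dz}\,e^{z\Delta}e^{zA}w(t)=e^{z\Delta}Ve^{zA}w(t)
\]
from $0$ to $1$, and then from $1$ to $1+i\tau$. Since $e^{(1+i\tau)A}w(t)=g$, we obtain
\begin{equation}\label{duh}
|w(t)|\le|e^{(1+i\tau)\Delta}g|+C\int_0^1\Gamma_s*\nu\,ds+C\int_0^\rho|\Gamma_{1+i\sigma}|*\nu\,d\sigma .
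\end{equation}
The first integral is at most $eK_1*\nu=e(1-h_1)\le e(1-h_\mu)$. In the second one,
\[
|\Gamma_{1+i\sigma}(y)|=\frac{1}{4\pi\sqrt{1+\sigma^2}}\exp\Bigl(-\frac{|y|^2}{4(1+\sigma^2)}\Bigr).
\]

Fix $x$, and let $B$ and $\omega$ be as in Lemma \ref{cap}. The part of $\nu$ in $B$ contributes at most $C\omega\log\rho$ to the second integral at $x$. For $|y|\ge\rho^2$ and $\sigma\le\rho$, the kernel is at most $e^{-\rho^2/16}e^{-|y|^2/16\rho^2}$. Moreover, $\nu$ has mass at most $C$ on each unit disc, because $K_1*\nu\le1$. So the part of $\nu$ outside $B$ contributes at most $C\rho^3e^{-\rho^2/16}\le C/\rho$.

If $\omega\log\rho\le1$, we apply Lemma \ref{cap} in \eqref{duh}. If $\omega\log\rho>1$, the same lemma gives $1-h_\mu(x)\ge c$, and we use only $|w|\le C$. In both cases
\[
|w(t,x)|\le\norm{e^{(1+i\tau)\Delta}g}_\infty+\frac C\rho+C\bigl(1-h_\mu(x)\bigr).
\]
Apply the positive operator $(1+A)^{-1}$ and use \eqref{h2}. This yields
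\[
|u_k(t)|\le\Bigl(\norm{e^{(1+i\tau)\Delta}g}_\infty+\frac C\rho\Bigr)h_1+C(h_1-h_\mu).
\]

We place $t_0+[n,n+1)$ in $E(k,j,\eta)$ if $|e^{(1+i\tau_n)\Delta}g(x_n)|>\eta$ for some $\tau_n\in[n,n+1)$ and some $x_n$. Then (i) and (iii) hold. The functions $\psi_n=\overline{\Gamma_{1+i\tau_n}(x_n-\cdot)}$ satisfy
\[
|\angles{\psi_n,\psi_{n'}}|=|\Gamma_{2+i(\tau_n-\tau_{n'})}(x_n-x_{n'})|\le\frac{C}{1+|n-n'|}.
\]
So \eqref{gram} holds, and (ii) follows. \qed

\subsection{Proof of Lemma \ref{block} on a closed surface}
Let $\chi\in C_c^\infty(0,\infty)$ be real and equal to $1$ on $[1/4,1]$. The semiclassical dispersive estimate of \cite{BGT} states that, for some $c>0$,
\[
\norm{S(t)\chi^2(4^{-k}A)}_{L^1\to L^\infty}\le C|t|^{-1},\qquad0<|t|\le c2^{-k}.
\]
By \eqref{weyl}, this norm is also at most $C4^k$ for all $t$.

We place $4^{-k}[n,n+1)$ in $E(k,j,\eta)$ if $|u_k(t_n,x_n)|>\eta$ for some $t_n$ in that interval and some $x_n$. Then (i) and (iii) hold. Put
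\[
g=2^k\phi_k,\qquad\psi_n=2^{-k}S(-t_n)\chi(4^{-k}A)\delta_{x_n},
\]
so that $\angles{g,\psi_n}=u_k(t_n,x_n)$. If $2^j4^{-k}\le c2^{-k}$, the two bounds above give \eqref{gram} within each window. Otherwise $3j\le k$ forces $j\le C$, and the second bound alone gives \eqref{gram}. This proves (ii). \qed

\section{Linear and nonlinear estimates}

\subsection{Summation of the dyadic blocks}
We keep the setting and notation of Section 4 and assume $\norm{\phi}_X\le1$, so that $\sum a_k^2\le4$. By Lemma \ref{block}(ii),
\begin{equation}\label{meas}
|E(k,j,\eta)|\le C2^{-j}(a_k/\eta)^4 .
\end{equation}
We first dispose of the blocks of small size, of which there may be infinitely many.

\begin{lemma}\label{small}
Let $J\ge1$ be an integer. For $t\in[0,1)$ outside a set of measure at most $C2^{-J/2}$,
\[
\sup_x\sum_{k:\,a_k\le1/J}|u_k(t,x)|\le C .
\]
\end{lemma}

\begin{proof}
Remove the sets $E(k,j,j^{-6})$ for all $k\ge0$ and $j\ge J$. By \eqref{meas}, their union has measure at most $C\sum_{j\ge J}j^{24}2^{-j}\le C2^{-J/2}$.

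Fix a remaining time and a point $x$. Let $j(k)$ be the least $j\ge J$ such that
\[
d_{k,j+1}(x)\ge(j+1)^{-3}\theta_k(x).
\]
It exists because $d_{k,j}=\theta_k$ for large $j$. We apply Lemma \ref{block}(iii) with $j=j(k)$ and $\eta=j(k)^{-6}$.

By \eqref{tele}, $\sum_{k:\,j(k)=j}\theta_k(x)\le3(j+1)^4$. So the first terms in (iii) add up to at most
\[
\sum_{j\ge J}3(j+1)^4\bigl(j^{-6}+C2^{-j}\bigr)\le C .
\]
It remains to bound $\sum a_kd_{k,j(k)}(x)$. The indices with $j(k)=J$ and $a_k\le1/J$ contribute at most $3$, by \eqref{tele}. If $j(k)=j>J$, minimality gives $d_{k,j}(x)\le j^{-3}$. By Cauchy--Schwarz and \eqref{tele}, these indices contribute at most $2\bigl(\sum_j3j\cdot j^{-3}\bigr)^{1/2}\le C$.
\end{proof}

\begin{lemma}[Level set estimate]\label{level}
Let $m\ge N\ge1$ be integers. For $t\in[0,1)$ outside a set of measure at most $C(N)\,m^{10N}4^{-Nm}$,
\[
\norm{S(t)\phi}_\infty\le\Bigl(\frac{Nm\log4}{4\pi}\Bigr)^{1/2}+C\sqrt m ,
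\]
where the last constant $C$ is independent of $N$.
\end{lemma}

\begin{proof}
Put $J=4Nm$ and $\KK=\{k:a_k>1/J\}$, so that $\#\KK\le4J^2$. By Lemma \ref{small}, the blocks outside $\KK$ contribute at most $C$, except on a set of measure at most $C4^{-Nm}$.

For $k\in\KK$ let $E_k=E(k,2m,J^{-2})$, and put $\KK(t)=\{k\in\KK:t\in E_k\}$. Lemma \ref{block}(iii), Cauchy--Schwarz and \eqref{tele} give
\[
\sum_{k\in\KK\setminus\KK(t)}|u_k(t,x)|\le4J^2\bigl(J^{-2}+C4^{-m}\bigr)+C\sqrt m\le C\sqrt m ,
\]
where we used $J\le4m^2$.

Next let $l_1<\dots<l_N$ be elements of $\KK$ with $l_{i+1}\ge l_i+m$. We claim that
\begin{equation}\label{nest}
|E_{l_1}\cap\dots\cap E_{l_N}|\le\bigl(CJ^84^{-m}\bigr)^N .
\end{equation}
By \eqref{meas}, $|E_{l_1}|\le CJ^84^{-m}$. The set $E_{l_1}\cap\dots\cap E_{l_i}$ is a union of dyadic intervals of length $4^{-l_i}$, and hence of dyadic intervals of length $4^{m-l_{i+1}}$. In each of the latter, $E_{l_{i+1}}$ has relative measure at most $CJ^84^{-m}$, by Lemma \ref{block}(ii). So \eqref{nest} follows by induction. We remove all the intersections in \eqref{nest}. Their total measure is at most $(CJ^{10}4^{-m})^N$.

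For a remaining time $t$, let $l_1$ be the least element of $\KK(t)$, and let $l_{i+1}$ be the least element that is at least $l_i+m$. This procedure yields fewer than $N$ terms. Hence $\KK(t)$ is covered by fewer than $N$ disjoint ranges $[l_i,l_i+m-1]$, and $l_i\ge6m$ by Lemma \ref{block}(i). Let $v_i$ be the sum of the $u_k(t)$ with $k\in\KK(t)$ in the $i$-th range. It has spectrum in $[4^{l_i-1},4^{l_i+m-1}]$, and $\sum Q(v_i)\le1$. By Lemma \ref{bern},
\[
\sum_i\norm{v_i}_\infty\le\Bigl(\Bigl(\frac{m\log4}{4\pi}\Bigr)^{1/2}+C\Bigr)\sqrt N .
\]
Since $N\le m$, this completes the proof.
\end{proof}

\subsection{Linear estimates}
We can now prove \eqref{MT}. Let $0<\beta<4\pi$, and let $\Lambda_m$ be the bound in Lemma \ref{level}. Then
\[
\beta\Lambda_m^2=\kappa Nm\log4,\qquad\kappa=\frac{\beta}{4\pi}\bigl(1+C'N^{-1/2}\bigr)^2 .
\]
Fix $N$ so large that $\kappa<1$. Splitting $[0,1)$ according to the levels $\Lambda_m$, we get
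\[
\int_0^1e^{\beta\norm{S(t)\phi}_\infty^2}\,dt\le4^{\kappa N^2}+C(N)\sum_{m\ge N}4^{\kappa N(m+1)}m^{10N}4^{-Nm}<\infty .
\]
By Section 2, \eqref{MT} holds in settings (a) and (b), in which we work from now on.

\begin{lemma}\label{inhom}
Let $T\le1$ and $u(t)=S(t)\phi-i\int_0^tS(t-s)F(s)\,ds$, where $\norm{\phi}_X+\norm{F}_{L^1_TX}\le r$. Then, for $0<\beta<4\pi$ and $q<\infty$,
\[
\int_0^T\exp\bigl(\beta r^{-2}\norm{u(t)}_\infty^2\bigr)\,dt\le C_\beta+1,\qquad
\norm{u}_{L^q_TL^\infty}\le C_q\,r .
\]
\end{lemma}

\begin{proof}
The function $u/r$ is an average, with respect to a probability measure, of functions $\one_{\{t\ge s\}}S(t-s)\psi$ with $\norm{\psi}_X\le1$. Jensen's inequality and \eqref{MT} give the first bound, and the second follows from it.
\end{proof}

\subsection{Nonlinear estimates}
For every $b>4\pi$ we have $|f'(z)|+|f''(z)|\le C_be^{b|z|^2}$. By the chain rule, for $u,v\in X\cap L^\infty$,
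\begin{equation}\label{nl}
\norm{f(u)-f(v)}_X\le C_b\bigl(e^{b\norm{u}_\infty^2}+e^{b\norm{v}_\infty^2}\bigr)\bigl(\norm{u-v}_X+\norm{u-v}_\infty\norm{v}_X\bigr).
\end{equation}
As in \cite{IMM}, we split large data into a bounded part and a small part. For $R\ge1$ and $0<\rho<1$, set
\[
\BB(R,\rho)=\{p+\phi:\ \norm{p}_{D(A)}\le R,\ \norm{\phi}_X\le\rho\}.
\]
The projections $\one_{(K,\infty)}(A)$ tend to zero uniformly on compact subsets of $X$ as $K\to\infty$. Therefore
\begin{equation}\label{compact}
\text{the $\tfrac14$-neighbourhood of a compact subset of $X$ lies in some $\BB(R,\tfrac12)$.}
\end{equation}

\begin{lemma}\label{fix}
There are $T>0$, $b>4\pi$ and $C$, depending on $R$ and $\rho$, such that every $u_0\in\BB(R,\rho)$ gives rise to a solution on $[0,T]$ with
\begin{equation}\label{good}
\norm{f(u)}_{L^1_TX}+\int_0^Te^{b\norm{u(t)}_\infty^2}\,dt\le C .
\end{equation}
The map $u_0\mapsto u$ is Lipschitz from $\BB(R,\rho)$ to $C([0,T];X)$, with constant $C$.
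\end{lemma}

\begin{proof}
Choose $r\in(\rho,1)$ and $4\pi<b<b'<b''<4\pi r^{-2}$. Let $T\le1$ and $u_0=p+\phi$. For $F$ in the closed ball of radius $r-\rho$ in $L^1_TX$, put
\[
u_F(t)=S(t)u_0-i\int_0^tS(t-s)F(s)\,ds .
\]
By \eqref{markov}, $\norm{S(t)p}_\infty\le CR$. Hence
\[
b'\norm{u_F(t)}_\infty^2\le b''\norm{u_F(t)-S(t)p}_\infty^2+C(R,\rho),
\]
and Lemma \ref{inhom} gives $\int_0^Te^{b'\norm{u_F}_\infty^2}\,dt\le C(R,\rho)$.

Let $v_{F'}$ be defined in the same way from $v_0\in\BB(R,\rho)$ and $F'$. Define $q$ by $b/b'+2/q=1$. From \eqref{nl}, H\"older's inequality in time and Lemma \ref{inhom} we obtain
\begin{gather*}
\norm{f(u_F)}_{L^1_TX}\le C(R,\rho)\,T^{1/q},\\
\norm{f(u_F)-f(v_{F'})}_{L^1_TX}\le C(R,\rho)\,T^{1/q}\bigl(\norm{u_0-v_0}_X+\norm{F-F'}_{L^1_TX}\bigr).
\end{gather*}
For small $T$ the map $F\mapsto f(u_F)$ is thus a contraction of the ball. Its fixed point gives the solution, and it is a Lipschitz function of $u_0$.
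\end{proof}

\section{Proof of Theorems \ref{linthm}--\ref{instthm}}

Negative times are handled by complex conjugation, so we consider only $t\ge0$.

\subsection{Proof of Theorem \ref{linthm}}
It remains to treat $\beta>4\pi$, for which we use the test functions of \cite{Mo}. In setting (a), take the origin at a Lebesgue point of $V$ in $\Omega$. In setting (b), use isothermal coordinates. Fix a small disc $\{|x|\le r_0\}$. For $0<r<r_0$ put $\ell=\log(r_0/r)$ and
\[
\varphi_r(x)=(2\pi\ell)^{-1/2}\min\bigl(\ell,\ \log_+(r_0/|x|)\bigr).
\]
Then $\norm{\nabla\varphi_r}_2=1$ and $\int(1+V)\varphi_r^2=O(1/\ell)$. Also $\varphi_r=(\ell/2\pi)^{1/2}$ for $|x|\le r$. In this subsection constants may depend on $\Omega$ and $V$.

Let $\phi=\varphi_r/\norm{\varphi_r}_X$. Let $\chi_r\ge0$ be supported in $\{|x|\le r\}$, with integral $1$ and $\norm{\chi_r}_X\le Cr^{-2}$. Then $|\partial_t\angles{S(t)\phi,\chi_r}|\le Cr^{-2}$. Hence
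\[
\norm{S(t)\phi}_\infty\ge(\ell/2\pi)^{1/2}-C\qquad\text{for }0\le t\le r^2 .
\]
The integral in \eqref{MT} is therefore at least $r_0^2\exp\bigl((\beta/2\pi-2)\ell-C\sqrt\ell\,\bigr)$. This tends to infinity as $r\to0$. \qed

\subsection{Proof of Theorem \ref{locthm}}
Existence follows from Lemma \ref{fix} and \eqref{compact}.

To prove uniqueness, let $u$ be a solution satisfying \eqref{good}, and let $u+w$ be any other solution. Fix $b_0\in(4\pi,b)$, and choose $b_1$ such that $b_0(\xi+\zeta)^2\le b\xi^2+b_1\zeta^2$ for all real $\xi,\zeta$. As long as $b_1\norm{w}_X^2\le\beta_0$, \eqref{trud} gives
\begin{equation}\label{diff}
\frac{d}{dt}\norm{w}_2^2\le Ce^{b\norm{u}_\infty^2}\int|w|^2e^{b_1|w|^2}\le Ce^{b\norm{u}_\infty^2}\norm{w}_2^2 .
\end{equation}
If $w(0)=0$, the smallness condition holds for short times by continuity, and Gronwall's inequality gives $w=0$ there. So the set of times at which two solutions agree is open and closed. This proves uniqueness and defines the maximal solution.

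If $I$ is a compact subinterval of the lifespan, then $u(I)$ is compact in $X$. By \eqref{compact}, finitely many applications of Lemma \ref{fix} give the Lipschitz dependence, as well as \eqref{good} on $I$. By Lemma \ref{static}, $F=f(u)$ belongs to $L^\infty(I;L^2)$.

The $L^2$ norm is conserved because $\angles{f(u),u}$ is real. For the Hamiltonian, let $R_\epsilon=(1+\epsilon A)^{-1}$ and $u_\epsilon=R_\epsilon u$. Then $u_\epsilon\in W^{1,1}(I;X)\cap C(I;D(A))$, and
\[
\HH(u_\epsilon(t))-\HH(u_\epsilon(0))=2\int_0^t\operatorname{Im}\angles{Au_\epsilon+R_\epsilon F,\ f(u_\epsilon)-R_\epsilon F}\,ds .
\]
As $\epsilon\to0$, the first entry converges in $X^*$ for each $s$, and it is uniformly bounded there. By \eqref{markov} and \eqref{nl}, the second entry is bounded in $X$ by $Ce^{b\norm{u(s)}_\infty^2}$. For almost every $s$ it tends to zero in $L^2$, and hence weakly in $X$. Dominated convergence and the continuity of $\HH$ give $\HH(u(t))=\HH(u_0)$.

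Finally, let $u_0\in D(A)$. Duhamel's formula gives $\norm{u(\tau)-u_0}_2\le C\tau$. For small $\tau$, \eqref{diff} applies to $w=u(\cdot+\tau)-u$. So $u$ is Lipschitz from $I$ to $L^2$, and $Au=i\partial_tu-F\in L^\infty(I;L^2)$. \qed

\subsection{Proof of Theorem \ref{globthm}}
Since $\HH(v)>0$ for $v\ne0$, the condition $\HH(u_0)\le1$ implies \eqref{thr}. Assume \eqref{thr}, and suppose that the lifespan $T^*$ is finite. The conservation laws bound $u$ in $X$. Choose $t_n\uparrow T^*$ such that $u(t_n)\to v$ weakly in $X$ and almost everywhere.

No mass is lost in this limit. In setting (b) this is Rellich's theorem. In setting (a) we argue as in \cite{CIMM}. For $\chi_L=\min(1,(|x|/L-1)_+)$,
\[
\Bigl|\frac{d}{dt}\int\chi_L|u|^2\Bigr|=2\Bigl|\operatorname{Im}\int\bar u\,\nabla u\cdot\nabla\chi_L\Bigr|\le\frac{C(u_0)}{L}.
\]
So the mass outside a large disc is uniformly small on $[0,T^*)$, and Rellich's theorem applies again. Thus $u(t_n)\to v$ in $L^2$ and $\norm{v}_2=\norm{u_0}_2$.

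Weak convergence and Fatou's lemma now give
\[
\limsup\norm{u(t_n)-v}_X^2\le\HH(u_0)-\HH(v)<1 .
\]
Approximating $v$ by an element of $D(A)$, we find $R$ and $\rho<1$ such that $u(t_n)\in\BB(R,\rho)$ for all large $n$. Lemma \ref{fix} then continues $u$ beyond $T^*$, a contradiction.

If $\HH(u_0)\le1-\varepsilon$, then for all $t$ and $K>0$,
\[
\norm{\one_{(K,\infty)}(A)u(t)}_X^2\le(1+K^{-1})(1-\varepsilon).
\]
Taking $K$ large, we see that $u(t)$ stays in a set $\BB(R',\rho)$ which depends only on $\varepsilon$ and the bound on the mass. Iterating Lemma \ref{fix} gives the Lipschitz estimate. \qed

\subsection{Proof of Theorem \ref{instthm}}
We use the functions $\varphi_r$ of Section 6.1. If $\gamma>1$, then $\HH(\gamma\varphi_r)\to\infty$ as $r\to0$, because of the contribution of $\{|x|\le r\}$. If $0<\gamma<1$, then $W(\gamma\varphi_r)\le(r_0/|x|)^{2\gamma^2}$ on the disc, and dominated convergence gives $\HH(\gamma\varphi_r)\to\gamma^2$. Since $\HH(\gamma\varphi_r)$ is continuous and increasing in $\gamma$, there are $\gamma_r\to1$ with $\HH(\gamma_r\varphi_r)=1+\varepsilon$.

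Fix $\eta\in(0,\delta_0]$ with $(1+\eta)^2<1+\varepsilon$, and fix $\delta\in(0,1)$. Let $u^r$ and $v^r$ be the solutions with data $\gamma_r\varphi_r$ and $(1-\delta)\varphi_r$. Their $L^2$ norms tend to zero, and $\norm{u^r(0)-v^r(0)}_X\to\delta$. For small $r$ we have $\HH(v^r)<1$, so $v^r$ is global. Also $v^r(0)\in\BB(1,1-\delta/2)$. By \eqref{good}, there are times $s_r\in[0,\delta]$ with $\norm{v^r(s_r)}_\infty\le M$, where $M$ is independent of $r$.

Suppose that, along a sequence $r\to0$, we have $\norm{u^r(t)-v^r(t)}_X\le\eta$ at all times $t\le\delta$ in the lifespan of $u^r$. By \eqref{compact} and Lemma \ref{fix}, $u^r$ then exists on all of $[0,\delta]$. Lemma \ref{static}, applied with $p=v^r(s_r)$ and $w=u^r(s_r)-v^r(s_r)$, shows that $\int W(u^r(s_r))\to0$. Since $Q(v^r)<1$, conservation of the Hamiltonian gives
\[
1+\varepsilon=\HH(u^r(s_r))\le(1+\eta)^2+o(1),
\]
which is false.

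Hence, for all small $r$, the distance between $u^r$ and $v^r$ in $X$ exceeds $\eta$ at some time $t\le\delta$. Taking $\delta=1/n$ and $r=r_n$ small enough completes the proof. \qed

\end{document}
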